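\documentclass{amsart}
\usepackage{amssymb}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
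\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Quantum cellular automata have integer central charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the anyons of a commuting projector Hamiltonian at the surface
of a three-dimensional quantum cellular automaton always have integer
central charge. In particular, the Fibonacci and Ising Witt classes do not
occur, so the conjectured classification of these automata by the Witt
group of modular categories is false.
\end{abstract}

\maketitle

\section*{Introduction}

A quantum cellular automaton (QCA) is an automorphism of the algebra of
local operators on a lattice of finite-dimensional spins which enlarges
supports by a bounded amount. In dimensions one and two, every QCA is stably
a composition of a finite depth circuit and shifts \cite{GNVW,FH}. In
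dimension three, Haah, Fidkowski and Hastings \cite{HFH} found an example of
a new kind, related to the three-fermion modular category. In general,
cutting a three-dimensional QCA along a plane gives a two-dimensional
algebra of operators, called an invertible subalgebra \cite{Haah2}. This
algebra may contain a commuting projector Hamiltonian whose anyons are
chiral.

It has been conjectured that taking the Witt class of these anyons
identifies the group of three-dimensional QCA, modulo circuits and shifts,
with the Witt group of unitary modular categories; see
\cite{Haah1,Shirley,Haah2}. The evidence comes from Clifford QCA
\cite{HFH,Haah1} and from the chiral semion QCA and its relatives
\cite{Shirley}. In all of these examples the anyons are abelian. As far as
we know, no Witt class has been excluded, and it was open whether the
Fibonacci or the Ising category can be obtained in this way.

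In this paper we show that the conjecture fails.

\begin{theorem*}
If a commuting projector Hamiltonian in a two-dimensional invertible
subalgebra has anyon category $\B$, then the central charge of $\B$ is an
integer.
\end{theorem*}

Thus neither the Fibonacci category (central charge $14/5$) nor the Ising
category (central charge $1/2$) occurs, even up to Witt equivalence. The
classes which do occur lie in a subgroup of infinite index.

Our setting resembles Kirillov's treatment of the Levin--Wen model
\cite{Kir}. There the space of states with an excitation in a disk is cut
out by commuting projectors, it is labeled by an object of the anyon
category, and string nets which go around the disk act on it. We form
analogous spaces for an arbitrary commuting Hamiltonian and look at their
dimensions $n_a$. A loop of color $x$ around the disk is a product of three
operators, and no spin is touched by all three. The trace of such a product
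does not depend on the order of the factors. On the other hand, changing the
order changes the string net: after summing over the color of one more
strand, with the weights $d_w$ that also define the projectors in \cite{Kir}, the
trace gets multiplied by the twist $\theta_x$. This gives linear equations
for the $n_a$, and these have a nonzero solution in nonnegative integers
only if the central charge is an integer. For the Fibonacci category, the
equation says that the ratio of two of these integers is the golden ratio.

Several related ideas are known. Kitaev \cite{Kitaev} argued, using energy
currents, that commuting Hamiltonians in the full operator algebra cannot be
chiral; see also \cite{KS}. This conclusion does not extend to invertible
subalgebras, where central charges $1$, $2$ and $4$ appear. In one
dimension, Evans and Jones \cite{EJ} showed that finite-dimensional spins
force fusion category symmetries to have integer dimensions. Our loop
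operators are versions of the global intertwiners of Fredenhagen, Rehren and
Schroer \cite{FRS}. For Drinfeld centers, equations of the kind we obtain
follow from the work of Ng and Schauenburg on indicators \cite{NS}.

The conjecture is usually stated without a formal definition of the anyon
category. We use the operator-algebraic one, namely the category of
superselection sectors of a ground state with local topological order and
Haag duality (Definition~\ref{d:anyons}). Spins are bosonic and
finite-dimensional, and locality is strict; translation invariance is not
assumed. We prove nothing about noncommuting surface Hamiltonians, and we do
not determine which Witt classes of integer central charge occur.

\subsection*{Notation}
All algebras are unital $*$-algebras over $\mathbb{C}$, and projectors are
self-adjoint. A region of the plane is identified with the set of points of
$\Z^2$ in it. We fix a number $\ell>0$ which bounds all the ranges appearing
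below, and write $X^\ell$ for the $\ell$-neighborhood of a region $X$.

A \emph{cone} is either of the two regions bounded by two distinct rays with
a common apex, with or without its boundary. Thus the complement $\Lambda^c$
of a cone $\Lambda$ is again a cone. The \emph{arc} of a cone is the closed
arc of directions in which it extends to infinity. We denote by $\Lambda^+$
a translate of $\Lambda$ along its bisector which contains $\Lambda^\ell$,
the length of the translation depending only on the opening angle.

\section{Modular categories: an overview}\label{s:modular}

This section fixes notation and recalls the arithmetic result we need. Our
reference for modular categories is \cite{BK}.

Let $\B$ be a unitary modular category, with its canonical ribbon structure
and with braiding $\eps$. We denote by $\Irr(\B)$ the set of classes of
simple objects, by $d_a>0$ their dimensions, by $\theta_a$ their twists, and
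by $N_{ab}^y$ the fusion multiplicities. The double braiding
$M_{a,b}=\eps(b,a)\eps(a,b)$ acts on a summand $y$ of $a\otimes b$ as
$\theta_y/(\theta_a\theta_b)$. Let $s_{ab}$ be the categorical trace of
$M_{a,b}^{-1}$. Then $s_{a\one}=d_a$, and
\begin{equation}\label{e:standard}
 \sum_{y}N_{yx}^{a}\,d_y\theta_y=\theta_a\theta_x s_{ax},
 \qquad
 \sum_w d_wN_{bw}^y=d_bd_y .
\end{equation}
The \emph{central charge} $c(\B)\in\Q/8\Z$ is defined by
$$
 e^{2\pi i c(\B)/8}=\xi,\qquad
 \xi=\Bigl(\sum_a d_a^2\Bigr)^{-1/2}\sum_a d_a^2\theta_a .
$$
It depends only on the Witt class of $\B$ \cite[Section 5]{DMNO}. Let
$\gamma$ be a cube root of $\xi$; it is a root of unity.

\begin{theorem}[Galois symmetry; {\cite[Theorem II]{DLN}}]\label{t:galois}
For every $g\in\Gal(\overline{\Q}/\Q)$ there is a permutation $\hat g$ of
$\Irr(\B)$ such that, for all $a,x$,
$$
 g\Bigl(\frac{s_{ax}}{d_x}\Bigr)=\frac{s_{a,\hat g(x)}}{d_{\hat g(x)}},
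 \qquad
 g^2\Bigl(\frac{\theta_x}{\gamma}\Bigr)=\frac{\theta_{\hat g(x)}}{\gamma}.
$$
\end{theorem}

\begin{corollary}\label{c:galois}
Suppose that there are nonnegative integers $n_a$, not all zero, such that
\begin{equation}\label{e:main}
 (1-\theta_x)\sum_{a}n_as_{ax}=0\qquad\text{for all }x\in\Irr(\B).
\end{equation}
Then $c(\B)$ is an integer.
\end{corollary}
\begin{proof}
Take any $g$ and put $x=\hat g(\one)$. Then
$\sum_a n_as_{ax}=d_x\,g\bigl(\sum_a n_ad_a\bigr)\neq0$. Hence $\theta_x=1$,
and so $g^2(\gamma)=\gamma$. If $N$ is the order of $\gamma$, this says that
every unit of $\Z/N\Z$ has square $1$, which forces $N$ to divide $24$.
Therefore $\xi^8=\gamma^{24}=1$.
\end{proof}

\section{Invertible subalgebras}\label{s:invertible}

Attach a finite-dimensional Hilbert space to every point of $\Z^2$. Let
$\Mat$ be the algebra of operators with finite support, and $\Mat(X)$ the
subalgebra of those supported in $X$. Let $\tau$ be the normalized trace on
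$\Mat$. For a subalgebra $\A\subset\Mat$, we put $\A(X)=\A\cap\Mat(X)$ and
denote by $\A^\circ$ the commutant of $\A$ in $\Mat$.

\begin{definition}[\cite{Haah2}]
A subalgebra $\A\subset\Mat$ is \emph{invertible} if, for every $X$, each
element of $\Mat(X)$ is a finite sum of products $AB$ with $A\in\A(X^\ell)$
and $B\in\A^\circ(X^\ell)$.
\end{definition}

\begin{example}\label{x:qca}
Let $\al$ be a QCA on $\Z^3$ of range $r$. Regard the slab $-r<z\le r$ as a
lattice $\Z^2$ of larger spins. The operators in the slab which are images
under $\al$ of operators supported in $z\le0$ form an invertible subalgebra
\cite{Haah2}. It is called the \emph{boundary algebra} of $\al$.
\end{example}

\begin{lemma}\label{l:extend}
Let $\A$ be invertible. Every state $\ph$ of $\A$ extends to a state
$\tilde\ph$ of $\Mat$ such that $\tilde\ph(AB)=\ph(A)\tau(B)$ for $A\in\A$,
$B\in\A^\circ$. If two states agree on $\A(X^\ell)$, then their extensions
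agree on $\Mat(X)$.
\end{lemma}
\begin{proof}
It suffices to show that the surjection $\A\otimes\A^\circ\to\Mat$ is
injective. Both factors are unions of finite-dimensional $C^*$-algebras, so
a nonzero kernel would contain $p\otimes q$ for some nonzero projectors
$p,q$. As $\Mat$ is simple, we can write $1=\sum A_ipA_i'B_i$ with
$A_i,A_i'\in\A$ and $B_i\in\A^\circ$. Multiplying by $q$ on the left gives
$q=0$, a contradiction.
\end{proof}

The next observation is the source of all our identities.

\begin{lemma}\label{l:three}
Let $A_i\in\Mat(X_i)$ for $i=1,2,3$, where $X_1\cap X_2\cap X_3=\varnothing$.
Then $\tau(A_3A_2A_1)=\tau(A_2A_3A_1)$.
\end{lemma}
\begin{proof}
By linearity we may assume that each $A_i$ is a tensor product of one-site
operators. Both sides are then products over sites. At every site one of the
three factors is the identity, and the trace of the product of the other two
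does not depend on their order.
\end{proof}

\section{Anyons}\label{s:anyons}

From now on, $\A$ is an invertible subalgebra. In this section we recall how
a braided category is attached to a Hamiltonian in $\A$.

A \emph{commuting projector Hamiltonian} is a family of commuting projectors
$P_t\in\A$, called \emph{terms}. Each term is supported in a nonempty set of
diameter at most $\ell$, and each site belongs to finitely many of these
sets. For a finite set $D$ of terms, put
$$
 \St(D)=\{\text{states $\ph$ of $\A$ such that $\ph(P_t)=1$ for all
 $t\notin D$}\}.
$$
We impose two conditions. The first says that a topological charge cannot be
detected without going around it. It is a weak form of local topological
order.
\begin{enumerate}
\item[(H1)] The set $\St(\varnothing)$ consists of one state $\omega$. For
every finite $D$ and every arc, there is a cone $\Lambda$ with this arc such
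that all states in $\St(D)$ agree with $\omega$ on $\A(\Lambda)$.
\end{enumerate}
Since $\St(\varnothing)$ is a face of the state space, $\omega$ is pure. Let
$(\HH,\Omega)$ be its GNS representation, called the vacuum representation.
We omit its symbol and write $\RR(\Lambda)=\A(\Lambda)''\subset B(\HH)$. The
second condition is Haag duality with bounded spread.
\begin{enumerate}
\item[(H2)] For every cone $\Lambda$, the algebra $\RR(\Lambda)$ is properly
infinite, and $\RR(\Lambda^c)'\subset\RR(\Lambda^+)$.
\end{enumerate}

A \emph{sector} is a representation $\pi$ of $\A$ whose restriction to
$\A(\Lambda)$ is unitarily equivalent to that of the vacuum representation,
for every cone $\Lambda$. It is \emph{localized} in a cone $C$ if it acts on
$\HH$ and $\pi(A)=A$ for $A\in\A(C^c)$. Fix the direction of angle $0$, and
call a cone \emph{allowed} if its arc does not contain this direction. Call
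two cones $C,C'$ \emph{separated} if their arcs are disjoint and
$C^{++}\cap C'^{++}=\varnothing$. We use the following standard construction
\cite{BF,Naa,Ogata,BBC}.

\begin{enumerate}
\item[(S1)] Every sector is equivalent to one localized in any given cone.
For each cone $\Lambda$, it extends uniquely to a normal representation of
$\RR(\Lambda)$.
\item[(S2)] A sector localized in an allowed cone extends in this way to an
endomorphism of the algebra $\bigcup\RR(\Lambda)$, the union being taken
over allowed cones. These endomorphisms and their intertwiners form a strict
$C^*$-tensor category. The tensor product of $\al$ and $\be$ is the
composition $\al\be$, and for an intertwiner $f$ one has $f\otimes\id_\al=f$
and $\id_\al\otimes f=\al(f)$.
\item[(S3)] Endomorphisms localized in separated allowed cones commute. The
category has a unitary braiding $\eps$ such that $\eps(\al,\be)=1$ whenever
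$\al,\be$ are localized in separated allowed cones and the angles in the arc
for $\al$ are larger than those in the arc for $\be$. Here angles are taken
between $0^\circ$ and $360^\circ$.
\end{enumerate}

\begin{definition}\label{d:anyons}
A commuting projector Hamiltonian in $\A$ \emph{has anyon category} $\B$ if
it satisfies (H1) and (H2), and the finite direct sums of irreducible
sectors, with the structure above, form a unitary modular category $\B$.
\end{definition}

For Levin--Wen models, where $\A=\Mat$, the category of sectors is the
Drinfeld center \cite{BolsKjaer}, in agreement with \cite{Kir}. For Haag
duality in these models, see \cite{OPR,NPW}.

\section{Excited states}\label{s:excited}

We now fix a Hamiltonian with anyon category $\B$. For $a\in\Irr(\B)$, let
$\pi_a$ be a sector in the class $a$. If $\pi$ is a representation and $T$
is a set of terms, possibly infinite, we write
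$$
 \pi(P_T)=\prod_{t\in T}\pi(P_t)
$$
for the projector onto the common fixed vectors.

\begin{definition}
Let $D$ be a finite set of terms and $T$ its complement. The \emph{space of
excited states} of charge $a$ is $V_a(D)=\im\pi_a(P_T)$.
\end{definition}

These spaces play the role of the string-net spaces of a surface with one
boundary circle in \cite[Section 7]{Kir}.

\begin{theorem}\label{t:excited}
Let $D$ be a finite set of terms.
\begin{enumerate}
\item Every pure state in $\St(D)$ is given by a unit vector in one of the
spaces $V_a(D)$.
\item The spaces $V_a(D)$ are finite-dimensional.
\end{enumerate}
\end{theorem}

The proof is given in Section~\ref{s:technical}. It is the only place where
the invertibility of $\A$ is used.

Next we transfer Lemma~\ref{l:three} to the spaces of excited states. Choose
three cones, which we call \emph{wedges}, with the following arcs:
$$
 W_{31}\colon[-80^\circ,80^\circ],\qquad
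 W_{12}\colon[40^\circ,200^\circ],\qquad
 W_{23}\colon[160^\circ,320^\circ].
$$
The apex of each wedge is the point $2\ell e$, where $e$ is the unit vector
along its bisector. The $\ell$-neighborhood of the wedge then lies in the
half-plane $\langle z,e\rangle>0$. The three vectors $e$ add up to zero, so
\begin{equation}\label{e:notriple}
 W_{31}^\ell\cap W_{12}^\ell\cap W_{23}^\ell=\varnothing .
\end{equation}
Let $D_0$ be the set of terms which are not supported in any one wedge. It
is finite, because the interiors of the three arcs cover the circle.

\begin{theorem}\label{t:weights}
Let $D\supset D_0$ be finite. There are numbers $m_b\ge0$, $b\in\Irr(\B)$,
with sum $1$, such that for all $X_{ij}\in\RR(W_{ij})$
\begin{equation}\label{e:weights}
 \sum_b m_b\Tr\bigl(X_{23}^bX_{12}^bX_{31}^b\bigr)
 =\sum_b m_b\Tr\bigl(X_{12}^bX_{23}^bX_{31}^b\bigr).
\end{equation}
Here $X_{ij}^b$ is the compression of $\pi_b(X_{ij})$ to $V_b(D)$, and
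$\pi_b$ is extended to each $\RR(W_{ij})$ by \textup{(S1)}.
\end{theorem}
\begin{proof}
Let $T$ be the complement of $D$, and let $\Pi_R$ be the product of the
terms of $T$ supported in the ball of radius $R$. It is nonzero since
$\omega(\Pi_R)=1$. Let $\ph$ be a weak$^*$ limit point, as $R\to\infty$, of
the states $A\mapsto\tau(\Pi_RA)/\tau(\Pi_R)$ of $\A$. Then $\ph\in\St(D)$.

The set $\St(D)$ is a closed face of the state space, so its extreme points
are pure states. By Theorem~\ref{t:excited} and the Krein--Milman theorem,
there are positive operators $\delta_b$ on $V_b(D)$ such that
$\ph(A)=\sum_b\Tr(\delta_bA^b)$, where $A^b$ is the compression of
$\pi_b(A)$ to $V_b(D)$.

Let $\A_D\subset\A$ be the algebra of elements commuting with all terms of
$T$. It acts on each $V_b(D)$, and $\ph$ is a trace on it. For $A\in\A(X)$
with $X$ finite, put $A^\natural=QAQ$, where $Q$ is the product of the terms
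of $T$ which meet $X$. Then $A^\natural\in\A_D\cap\A(X^\ell)$, and
$A^\natural$ acts on $V_b(D)$ as $A^b$. The representations $\pi_b$ are
irreducible and pairwise inequivalent, so by the density theorem the map
$\A_D\to\bigoplus_b\End V_b(D)$ is onto. It follows that each $\delta_b$ is
a scalar $m_b\ge0$; we put $m_b=0$ if $V_b(D)=0$.

Suppose first that $X_{ij}\in\A(W_{ij})$. Each term of $T$ is supported in a
wedge, so $\Pi_R=\Pi_{31}\Pi_{12}\Pi_{23}$, where $\Pi_{ij}$ is a product of
terms of $T$ supported in $W_{ij}$. By \eqref{e:notriple}, we can apply
Lemma~\ref{l:three} to the operators $\Pi_{ij}X_{ij}^\natural$. This gives
$$
 \tau\bigl(\Pi_RX_{23}^\natural X_{12}^\natural X_{31}^\natural\bigr)
 =\tau\bigl(\Pi_RX_{12}^\natural X_{23}^\natural X_{31}^\natural\bigr).
$$
Dividing by $\tau(\Pi_R)$ and passing to the limit, we get
\eqref{e:weights}. The maps $X_{ij}\mapsto X_{ij}^b$ are normal and have
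finite-dimensional range, so the identity extends to
$X_{ij}\in\RR(W_{ij})$. Finally, the $m_b$ are not all zero, and we rescale
them to have sum $1$.
\end{proof}

\section{Integrality of the central charge}\label{s:main}

We are ready for the main result.

\begin{theorem}\label{t:main}
Suppose that a commuting projector Hamiltonian in an invertible subalgebra
has anyon category $\B$. Then the numbers $n_a=\dim V_a(D_0)$ satisfy
equations \eqref{e:main}. Consequently, $c(\B)$ is an integer.
\end{theorem}

Since $\Omega\in V_\one(D_0)$, the last statement follows from the first by
Corollary~\ref{c:galois}. The remainder of the section is devoted to
equations \eqref{e:main}.

Let $T$ be the complement of $D_0$. For an object $\al$ of $\B$, the
projector $\al(P_T)$ has finite rank. For $f\in\End(\al)$ we put
\begin{equation}\label{e:bracket}
 \langle f\rangle=\Tr\bigl(f\,\al(P_T)\bigr)
 =\sum_a n_a\Tr\bigl(f|_{\Hom(a,\al)}\bigr).
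\end{equation}
The second equality is obtained by decomposing $\al$ into simple objects.

Choose four cones with arcs
\begin{align*}
 C_1&\colon[50^\circ,70^\circ],& C_0&\colon[110^\circ,130^\circ],\\
 C_2&\colon[170^\circ,190^\circ],& C_3&\colon[290^\circ,310^\circ].
\end{align*}
If their apexes are far enough from the origin along their bisectors, then
these cones are pairwise separated and the following holds.
\begin{itemize}
\item For $\{i,j,k\}=\{1,2,3\}$, the cones $C_i^{++},C_j^{++}$ lie in a cone
$\Gamma$ with $\Gamma^+\subset W_{ij}$, while $C_k^{++}$ is disjoint from
$W_{ij}$.
\item The cone $C_0$ is disjoint from $W_{31}$ and $W_{23}$.
\end{itemize}
Inside $C_1$ choose two separated cones $C_1',C_1''$, the angles for $C_1'$
being the smaller ones.

Fix $x,w\in\Irr(\B)$. We choose representatives of sectors localized as
follows; the cones are listed in order of increasing angle.
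$$
\begin{array}{c|ccccc}
 \text{cone}&C_1'&C_1''&C_0&C_2&C_3\\ \hline
 \text{sector}&\rho_1&\eta&\pi_b&\rho_2&\sigma\\
 \text{class}&x&w&b&x&x^*
\end{array}
$$
By (S3), the five endomorphisms commute with each other. Choose an isometry
$r\in\Hom(\one,\rho_1\sigma)$ and a unitary $u\in\Hom(\rho_1,\rho_2)$, and
let $v=ur\in\Hom(\one,\rho_2\sigma)$. An intertwiner between representations
which are localized in a cone $\Gamma$ commutes with $\A(\Gamma^c)$. So (H2)
gives
\begin{equation}\label{e:supports}
 r\in\RR(W_{31}),\qquad \eta(u)\in\RR(W_{12}),\qquad v\in\RR(W_{23}).
\end{equation}
These operators are the three pieces of a strand of color $x$ going around
the origin. Writing $\pi=\pi_b\eta$, we compose them in two different
orders:
\begin{align*}
 L_{b,w}&=v^*\,\pi(u)\,r\colon&
 \pi&\to\pi\rho_1\sigma\to\pi\rho_2\sigma\to\pi,\\
 L'_{b,w}&=\pi(u)\,v^*\,r\colon&
 \pi\rho_2&\to\pi\rho_1\rho_2\sigma\to\pi\rho_1\to\pi\rho_2 .
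\end{align*}
The theorem is a consequence of the next two lemmas.

\begin{lemma}\label{l:main1}
There are numbers $m_b\ge0$ with sum $1$, independent of $x$ and $w$, such
that
$$
 \sum_b m_b\langle L_{b,w}\rangle=\sum_b m_b\langle L'_{b,w}\rangle .
$$
\end{lemma}

\begin{lemma}\label{l:main2}
We have
$$
 \langle L_{b,w}\rangle
   =\frac1{d_x}\sum_{y}N_{bw}^y\,\frac{n_ys_{yx}}{d_y},
 \qquad
 \langle L'_{b,w}\rangle
   =\frac1{d_x}\sum_{y,a}N_{bw}^yN_{yx}^a\,\frac{n_a\theta_y}{\theta_a}.
$$
\end{lemma}

Indeed, substitute these formulas in Lemma~\ref{l:main1}, multiply by
$d_xd_w$, and sum over $w$. By \eqref{e:standard}, both sides acquire the
positive factor $\sum_bm_bd_b$. After canceling it, we are left with
$$
 \sum_yn_ys_{yx}
 =\sum_{a}\frac{n_a}{\theta_a}\sum_yN_{yx}^ad_y\theta_y
 =\theta_x\sum_an_as_{ax},
$$
which is \eqref{e:main}. It remains to prove the lemmas.

\begin{proof}[Proof of Lemma~\ref{l:main1}]
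For $j=1,2,3$, let $T_j\subset T$ be the set of terms which meet $C_j$. Let
$T_0$ consist of the remaining terms of $T$. For $\al$ localized in $C_j$,
put $[\al]_j=\al(P_{T_j})$. This projector commutes with $\A((C_j^+)^c)$, so
it lies in $\RR(C_j^{++})$. Put $E=\pi_b(P_{T_0})$.

Let $\al_j$ be localized in $C_j$ for $j=1,2,3$. The representation
$\pi_b\al_1\al_2\al_3$ sends $P_t$ to $\al_j(P_t)$ if $t\in T_j$ with
$j\ne0$, and to $\pi_b(P_t)$ if $t\in T_0$. Hence
\begin{equation}\label{e:factor}
 (\pi_b\al_1\al_2\al_3)(P_T)=[\al_1]_1[\al_2]_2[\al_3]_3\,E,
\end{equation}
and the four factors commute.

Let $D_k$ be the union of $D_0$ and those terms of $T_1\cup T_2\cup T_3$
which are supported in the ball of radius $k$. The projector onto $V_b(D_k)$
is
$$
 p_k=Eq_1q_2q_3,\qquad\text{where }
 q_j=\prod_{t\in T_j\setminus D_k}P_t\ \in\RR(C_j^+).
$$
As $k\to\infty$, each $q_j$ tends strongly to $1$, because any given vector
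$A\Omega$ with $A\in\A$ is eventually fixed by it. So $p_k\to E$ strongly.

Theorem~\ref{t:weights} gives weights $m^{(k)}_b$ for the set $D_k$. They do
not depend on $x$ or $w$. Passing to a subsequence, we may assume that they
converge to some $m_b$. We apply \eqref{e:weights} to
$$
 X_{31}=r\,[\eta]_1[\one]_3,\qquad
 X_{12}=\eta(u)\,[\eta\rho_1]_1[\one]_2,\qquad
 X_{23}=v^*\,[\rho_2]_2[\sigma]_3 .
$$
By \eqref{e:supports}, $X_{ij}\in\RR(W_{ij})$. Since $\pi_b$ is localized in
$C_0$, its normal extensions to $\RR(W_{31})$ and $\RR(W_{23})$ are identity
maps. Thus the three operators which get compressed are $X_{31}$, $X_{23}$
and
$$
 Y=\pi_b(X_{12})=\pi(u)\,[\eta\rho_1]_1[\one]_2 .
$$
Each of the traces in \eqref{e:weights} has the form
\begin{equation}\label{e:trace}
 \Tr\bigl(p_kZ'\,p_kZ\,p_kX_{31}\,p_k\bigr),
\end{equation}
with $(Z',Z)=(X_{23},Y)$ on the left side and $(Z',Z)=(Y,X_{23})$ on the
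right side. We have $Z=Ze$, where $e=[\one]_2$ in the first case and
$e=[\rho_2]_2$ in the second. Both $e$ and $q_2$ commute with $E$. They also
commute with $X_{31}$, $q_1$ and $q_3$, since $C_2^{++}$ is disjoint from
$W_{31}$. Therefore
$$
 e\,p_kX_{31}\,p_k=Eq_1q_3\,r\,K\,q_1q_2q_3,
 \qquad K=[\eta]_1\,e\,[\one]_3\,E .
$$
By \eqref{e:factor}, $K=\pi(P_T)$ in the first case and $K=(\pi\rho_2)(P_T)$
in the second. So $K$ has finite rank and does not depend on $k$. All other
factors are uniformly bounded and converge strongly. Hence \eqref{e:trace}
converges to $\Tr(EZ'EZE\,rK)$.

An intertwiner $\al\to\be$ maps the image of $\al(P_T)$ into that of
$\be(P_T)$. Follow the image of $K$ through the three arrows in the
definition of $L_{b,w}$, respectively $L'_{b,w}$. By \eqref{e:factor}, every
projector $E$ or $[\,\cdot\,]_j$ met on the way acts as the identity. So the
limit is $\langle L_{b,w}\rangle$ in the first case and
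$\langle L'_{b,w}\rangle$ in the second.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:main2}]
By (S3) and the hexagon axioms,
$$
 \eps(\pi,\rho_1)=\eps(\rho_2,\pi)=\eps(\sigma,\rho_2)=1 .
$$
In particular, the double braiding $M\in\End(\pi\rho_2)$ equals
$\eps(\pi,\rho_2)$. Naturality gives
$\eps(\pi,\rho_2)\pi(u)=u\,\eps(\pi,\rho_1)$, that is,
\begin{equation}\label{e:monodromy}
 \pi(u)=M^{-1}u .
\end{equation}
Also, $W_{23}$ is an allowed cone disjoint from $C_0$ and $C_1$, so
$\pi(v)=\rho_1(v)=v$.

It follows that
$$
 L_{b,w}=v^*M^{-1}v
 =(\id_\pi\otimes v^*)(M^{-1}\otimes\id_\sigma)(\id_\pi\otimes v).
$$
As $v$ is an isometry, this is $d_x^{-1}$ times the partial trace of
$M^{-1}$ over $\rho_2$. It acts on a simple summand $y$ of $\pi$ as
$s_{yx}/(d_xd_y)$. The multiplicity of $y$ in $\pi$ is $N_{bw}^y$, so
\eqref{e:bracket} gives the first formula.

For the second one, we write the morphism $v^*r\colon\rho_2\to\rho_1$ as
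$$
 v^*r=(\id_{\rho_1}\otimes v^*)
      \bigl(\id_{\rho_1}\otimes\eps(\sigma,\rho_2)\bigr)
      (r\otimes\id_{\rho_2}).
$$
Identify $\rho_1$ and $\rho_2$ with $x$ by means of $u$, and $\sigma$ with
$x^*$ in such a way that $r$ and $v$ both become $d_x^{-1/2}\coev_x$. In a
unitary ribbon category, $\coev_x^*=\theta_x\ev_x\circ\,\eps(x,x^*)$, where
$\ev_x\colon x^*\otimes x\to\one$. Hence
$$
 \coev_x^*\circ\,\eps(x^*,x)=\theta_x\ev_x\circ\,M_{x^*,x}
 =\theta_x^{-1}\ev_x ,
$$
and the duality axiom gives $v^*r=\theta_x^{-1}d_x^{-1}u^*$. Together with
\eqref{e:monodromy}, this shows that
$$
 L'_{b,w}=\theta_x^{-1}d_x^{-1}M^{-1}.
$$
If $y$ is a simple summand of $\pi$ and $a$ is a simple summand of
$y\otimes x$, this operator acts on $a$ as $\theta_y/(\theta_ad_x)$. Now
apply \eqref{e:bracket}.
\end{proof}

Theorem~\ref{t:main} is proved.

\section{The Witt group}\label{s:witt}

Let $\mathcal W$ be the group of Witt classes of unitary modular categories
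\cite{DMNO}. We say that a class is \emph{realized} by a three-dimensional
QCA if the boundary algebra of this QCA contains a commuting projector
Hamiltonian whose anyon category lies in this class. Auxiliary spins may be
added, since the algebra remains invertible. The conjecture discussed in the
introduction implies that every class is realized.

\begin{corollary}\label{c:witt}
The classes realized by QCA lie in the kernel of the homomorphism
$\mathcal W\to\Q/\Z$ given by the central charge. This kernel has infinite
index. The classes of the Fibonacci category, of the Ising category, and of
$SU(2)_k$ for $k\ge2$, $k\ne4$, are not realized.
\end{corollary}
\begin{proof}
The first statement follows from Example~\ref{x:qca} and
Theorem~\ref{t:main}. The central charges of the listed categories are
$14/5$, $1/2$ and $3-6/(k+2)$. None of them is an integer, and their
denominators are unbounded.
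\end{proof}

\begin{example}
In the two smallest cases one can see the obstruction without Galois theory.
For the Fibonacci category, with simple objects $\one,x$, equation
\eqref{e:main} reads
$$
 \dim V_x(D_0)=\tfrac{1+\sqrt5}{2}\,\dim V_\one(D_0).
$$
For the Ising category, let $\psi$ be the fermion and $y$ the object of
dimension $\sqrt2$. Equation \eqref{e:main} for $x=\psi$ reads
$n_\one+n_\psi=\sqrt2\,n_y$. The Ising class has order $16$, so even the
torsion subgroup of $\mathcal W$ is not fully realized.
\end{example}

\begin{remark}
The surface theory of the QCA constructed in \cite{Shirley} is the chiral
semion, which has central charge $1$. One should therefore not expect any
restriction on $c(\B)$ beyond that of Theorem~\ref{t:main}.
\end{remark}

\section{Excited states: technical lemmas}\label{s:technical}

Here we prove Theorem~\ref{t:excited}. Both parts rest on the following
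estimate.

\begin{lemma}\label{l:dominate}
Let $D$ be a finite set of terms, $\Lambda$ a cone, and $F$ a finite set of
sites. There are finitely many elements $A_i\in\A$ such that
$$
 \ph(A)\le\sum_i\ph'(A_i^*AA_i)
$$
for all $\ph,\ph'\in\St(D)$ and all positive $A\in\A(\Lambda\cup F)$.
\end{lemma}
\begin{proof}
Apply (H1) to an arc which contains the arc of $\Lambda$ in its interior.
After translating the resulting cone inward, we get a cone $X$ such that all
states of $\St(D)$ agree on $\A(X^\ell)$. The set $\Lambda\setminus X$ is
finite, and we may enlarge $F$ to contain it.

Let $U$ run over the usual basis of $\Mat(F)$ consisting of clock and shift
unitaries. This basis contains $1$, so $A\le\sum_UU^*AU$. The right side is
a multiple of the partial trace of $A$ over $F$, and therefore lies in
$\Mat(X)$. By Lemma~\ref{l:extend},
$$
 \ph(A)\le\tilde\ph\Bigl(\sum_UU^*AU\Bigr)=\sum_U\tilde\ph'(U^*AU).
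$$
Write $U=\sum_jA_{U,j}B_{U,j}$, where $A_{U,j}\in\A$ and the elements
$B_{U,j}\in\A^\circ$ are orthonormal with respect to $\tau$. Then
$\tilde\ph'(U^*AU)=\sum_j\ph'(A_{U,j}^*AA_{U,j})$.
\end{proof}

\begin{lemma}\label{l:mobile}
The GNS representation of a pure state $\ph\in\St(D)$ is a sector.
\end{lemma}
\begin{proof}
Let $\pi$ be this representation, $\psi$ its cyclic vector, and $\Lambda$ a
cone. Take $B\in\A(F)$ with $F$ finite. By Lemma~\ref{l:dominate} with
$\ph'=\omega$, for positive $A\in\A(\Lambda)$ we have
$$
 \langle\pi(B)\psi,\pi(A)\pi(B)\psi\rangle
 \le\sum_i\langle BA_i\Omega,\,A\,BA_i\Omega\rangle .
$$
A positive functional dominated by a normal one is normal. As the vectors
$\pi(B)\psi$ are dense, the restriction of $\pi$ to $\A(\Lambda)$ is normal
with respect to the vacuum representation. Exchanging $\ph$ and $\omega$, we
see that the two restrictions are quasi-equivalent.

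This holds for $\Lambda^c$ as well. So the commutant of $\A(\Lambda)$, in
either representation, contains a unital copy of $\RR(\Lambda^c)$, and is
properly infinite by (H2). Quasi-equivalent representations on separable
Hilbert spaces with properly infinite commutants are unitarily equivalent
\cite[Section V.3]{Tak}.
\end{proof}

The representation in Lemma~\ref{l:mobile} is irreducible, so it is
equivalent to some $\pi_a$. Its cyclic vector is fixed by all terms outside
$D$. This proves part (1) of Theorem~\ref{t:excited}. Part (2) is our last
lemma.

\begin{lemma}
For every $a\in\Irr(\B)$, the space $V_a(D)$ is finite-dimensional.
\end{lemma}
\begin{proof}
By (H1), there is an allowed cone $\Lambda$ such that all states of $\St(D)$
agree with $\omega$ on $\A(\Lambda^c)$. Represent $a$ and $a^*$ by sectors
$\rho,\bar\rho$ localized in $\Lambda$. Choose isometries
$h\in\Hom(\one,\bar\rho\rho)$ and $\bar h\in\Hom(\one,\rho\bar\rho)$ with
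$\rho(h^*)\bar h=d_a^{-1}$. By (H2), the formula $\Phi(Z)=h^*\bar\rho(Z)h$
defines a unital positive map $\RR(\Lambda^+)\to\RR(\Lambda^{++})$. We have
$Z=d_a\,\rho\bigl(h^*\bar\rho(Z)\bigr)\bar h$, and since
$\bar h\bar h^*\le1$, this gives the Pimsner--Popa inequality
\begin{equation}\label{e:PP}
 ZZ^*\le d_a^2\,\rho\bigl(\Phi(ZZ^*)\bigr),\qquad Z\in\RR(\Lambda^+).
\end{equation}

Each unit vector $\psi\in V_a(D)$ defines a state
$\langle\psi,\rho(\cdot)\psi\rangle$ in $\St(D)$. Apply
Lemma~\ref{l:dominate} to the cone $\Lambda^{++}$, with $\ph'=\omega$. We
obtain a normal positive functional $\chi$ on $\RR(\Lambda^{++})$,
independent of $\psi$, such that
\begin{equation}\label{e:chi}
 \langle\psi,\rho(A)\psi\rangle\le\chi(A)
\end{equation}
for positive $A\in\A(\Lambda^{++})$. By the Kaplansky density theorem, the
same holds for positive $A\in\RR(\Lambda^{++})$.

Now let $\psi_1,\dots,\psi_n\in V_a(D)$ be orthonormal. By the choice of
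$\Lambda$ and polarization,
$\langle\psi_i,A\psi_j\rangle=\delta_{ij}\,\omega(A)$ for
$A\in\A(\Lambda^c)$. So the closures of the subspaces $\A(\Lambda^c)\psi_i$
are mutually orthogonal. The projectors $p_i$ onto them lie in
$\RR(\Lambda^c)'\subset\RR(\Lambda^+)$. By \eqref{e:PP} and \eqref{e:chi},
$$
 n=\sum_i\langle\psi_i,p_i\psi_i\rangle
 \le d_a^2\sum_i\chi\bigl(\Phi(p_i)\bigr)\le d_a^2\,\chi(1).
$$
Thus $\dim V_a(D)\le d_a^2\chi(1)$.
\end{proof}

\end{document}
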